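\documentclass[times]{elsarticle}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\eop}{\hspace*{\fill}$\Box$}
\newproof{pf}{Proof}
\newenvironment{proof}{\begin{pf}}{\eop\end{pf}}
\DeclareMathOperator{\crs}{cr}

\begin{document}
\begin{frontmatter}
\title{Embedding Planar and Minor-Free Graphs into Two-Dimensional Grids with Optimal Edge-Congestion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the worst-case edge-congestion of planar graphs on two-dimensional grids slightly larger than the guest graph. For any fixed $\epsilon>0$, we prove that a graph with $N$ nodes, maximum degree $\Delta$, and an excluded minor of a fixed size can be embedded into any such grid with at least $(1+\epsilon)N$ nodes and constant aspect ratio, with an edge-congestion of $O(\Delta+\sqrt{\Delta\log N})$. We give a matching lower bound for planar graphs. The previous upper bound, which also allows $\epsilon=0$, was $O(\Delta\log N)$. Our result follows from a bound in terms of the crossing number that is within a factor of $O(\sqrt{\log N})$ of the optimum for every graph. It also implies that every planar graph of maximum degree $4$ has a VLSI layout of area $O(N\log N)$. This closes the gap between the $O(N\log^2N)$ bound of Leiserson and Valiant and the $\Omega(N\log N)$ bound of Leighton. The proof combines a decomposition obtained from a disk packing with a method, based on optimal transport, for enlarging the holes of a layout to prescribed areas.
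\end{abstract}
\end{frontmatter}

\section{Introduction}
An \emph{embedding} of a guest graph $G$ into a host graph $M$ places the nodes of $G$ on distinct nodes of $M$ and routes every edge of $G$ along a path of $M$. Its \emph{edge-congestion} is the largest number of routes sharing an edge of $M$. When $M$ is a two-dimensional grid, this number measures both the contention in a mesh computer simulating $G$ and the area of a circuit realizing $G$. Indeed, for maximum degree at most $4$, an embedding into an $n$-node grid with edge-congestion $c$ becomes a VLSI layout of area $O(c^2n)$ when each row and column is replaced by $O(c)$ tracks \cite{Ul84,Ma15}. Throughout, $G$ is a simple graph with $N\ge2$ nodes, maximum degree $\Delta$, and crossing number $\crs(G)$.

\subsection*{Previous Results}
Matsubayashi \cite{Ma15} embedded graphs with recursive node-separators of size $O(n^\alpha)$ into grids of a fixed dimension $d$ with at least $N$ nodes and constant aspect ratio. In the critical case $d=1/(1-\alpha)$, his edge-congestion is $O(\Delta\log N)$. Its main application is to graphs with an excluded minor on two-dimensional grids. For $d=2$ and bounded degree, the logarithm is necessary if only the separator size is known \cite{Le84}, but the graphs showing this are not planar.

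The same logarithm appears in VLSI layout. Leiserson \cite{Le80} and Valiant \cite{Va81} laid out planar graphs of maximum degree $4$ in area $O(N\log^2N)$, while Leighton \cite{Le84} showed that the tree of meshes needs area $\Omega(N\log N)$. For arbitrary graphs of maximum degree $4$, Bhatt and Leighton \cite{BL84} gave the bound $O((N+\crs(G))\log^2N)$. To our knowledge, these upper bounds have not been improved. In particular, no edge-congestion of $o(\log N)$ was known for bounded-degree planar graphs, even on grids with $O(N)$ nodes. Table~\ref{tb} compares these results with ours.

\begin{table}[ht]
\caption{Worst-case bounds for two-dimensional hosts.}\label{tb}
\centering\footnotesize
\begin{tabular}{llll}
\hline
Guest graph & Criterion & Previous upper bound & This paper\\
\hline
excluded minor & congestion & $O(\Delta\log N)$ \cite{Ma15} & $\Theta(\Delta+\sqrt{\Delta\log N})$\\
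 & & on $N$ nodes & on $(1+\epsilon)N$ nodes\\
planar, $\Delta\le4$ & area & $O(N\log^2N)$ \cite{Le80,Va81} & $O(N\log N)$, tight by \cite{Le84}\\
any, $\Delta\le4$ & area & $O((N+\crs)\log^2N)$ \cite{BL84} & $O((N+\crs)\log N)$\\
\hline
\end{tabular}
\end{table}

\subsection*{Contributions and Technical Overview}
Our main theorem replaces the separator hypothesis by the quantity
\[
Q:=N+\crs(G)+\sum_{v\in V(G)}\deg(v)^2 .
\]
\begin{theorem}\label{th:main}
Let $0<\epsilon\le1$, $\ell_1\le\ell_2$, and $\ell_1\ell_2\ge(1+\epsilon)N$. Any graph $G$ can be embedded into the $\ell_1\times\ell_2$-grid with an edge-congestion of
\[
O\left(\Delta+\frac{\sqrt Q}{\epsilon}\left(\sqrt{\frac{\log N}{N}}+\frac1{\ell_1}\right)\right),
\]
where the implied constant is absolute.
\end{theorem}
The term $1/\ell_1$ can be dropped if the aspect ratio $\ell_2/\ell_1$ is $O(\log N)$. Graphs with an excluded minor of a fixed size have $O(N)$ edges, and Dujmovi\'c, Kawarabayashi, Mohar, and Wood \cite{DKMW} proved that their crossing number is $O(\Delta N)$. Thus $Q=O(\Delta N)$ for $\Delta\ge1$, and we obtain the following.

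\begin{corollary}\label{cr:minor}
Fix $\epsilon>0$. Any graph with an excluded minor of a fixed size can be embedded into any two-dimensional grid with at least $(1+\epsilon)N$ nodes and aspect ratio $O(\log N)$, with an edge-congestion of $O(\Delta+\sqrt{\Delta\log N})$.
\end{corollary}
The dependence on both $N$ and $\Delta$ is optimal.
\begin{theorem}\label{th:lower}
For $5\le\Delta<N$, there is an $N$-node planar graph of maximum degree at most $\Delta$ all of whose embeddings into two-dimensional grids with $O(N)$ nodes have an edge-congestion of $\Omega(\Delta+\sqrt{\Delta\log N})$.
\end{theorem}
Applying Theorem~\ref{th:main} to a square grid with $\epsilon=1$, and then inserting tracks, gives the layout bound.
\begin{corollary}\label{cr:area}
Any graph of maximum degree at most $4$ has a VLSI layout of area $O((N+\crs(G))\log N)$. For planar graphs this is $O(N\log N)$.
\end{corollary}

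Theorem~\ref{th:main} is nearly optimal for each individual graph. If $G$ embeds into an $O(N)$-node grid with edge-congestion $c\ge1$, then $\Delta\le4c$ and $\crs(G)=O(c^2N)$. Hence, for fixed $\epsilon$ and constant aspect ratio, our bound is $O(c\sqrt{\log N})$.

On these hosts the theorem also recovers the critical case $d=2$ of \cite{Ma15}. Given recursive node-separators of size $O(\sqrt n)$, place each recursive piece on an arc of a circle, separator first, and draw the edges as chords. A piece with $n$ nodes owns the $O(\Delta\sqrt n)$ chords inside it that touch its separator. Each of them crosses $O(\Delta\sqrt n)$ chords owned by that piece or its descendants. Therefore $Q=O(\Delta^2N\log N)$, and Theorem~\ref{th:main} gives $O(\Delta\log N)$.

We fall short of \cite{Ma15} in two respects: our host needs $\epsilon N$ spare nodes, and we give no bound on dilation or running time.

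The proof has two parts. Recursive bisection of a bounded-degree planar graph gives cuts whose squared sizes may sum to $N\log N$, as happens already for a grid. In Sect.~\ref{sc:dec}, we keep each grid-like region intact and draw it as a \emph{plan} with holes for the remaining pieces. The resulting tree has depth $O(\log N)$, and the squared sizes of its plans sum to only $O(N)$.

In Sect.~\ref{sc:emb}, we enlarge the holes of a plan of size $T$ to arbitrary prescribed areas $A_i$. The result has side about $\sqrt{\sum A_i}+O(T)$, with no constant factor lost in the first term. The Cauchy--Schwarz inequality over the levels then bounds the total overhead in the side by $O(\sqrt{N\log N})$. Theorem~\ref{th:lower} is proved in Sect.~\ref{sc:low}.

Several ingredients are classical. Cutting disk packings by random circles comes from \cite{MTTV}, and the role of squared degrees from \cite{GM90}. Our local partition uses Whitney and Calder\'on--Zygmund arguments \cite{St70}. The need to control external edges during recursion is emphasized in \cite{BL84,Ma15}. The enlargement uses power diagrams with prescribed areas \cite{AHA} and Minty's parametrization of a monotone map \cite{Mi62}.

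\section{Preliminaries}
We write $B(x,r)$ for a closed disk, $|K|$ for the area of a plane set $K$, and $K^r$ for its closed $r$-neighborhood. The letter $C$ denotes absolute constants that may change between occurrences.

A \emph{weighted planar graph} $H$ is a loopless planar multigraph with node weights $w_v\ge1$, in which each node has at most four neighbors and at most $\min\{w_u,w_v\}$ edges join $u$ and $v$. Edges are always counted with multiplicity, so $v$ has at most $4w_v$ edges. For $U\subseteq V(H)$, an edge is \emph{internal} if both ends are in $U$ and \emph{external} if exactly one is. Let $e(U)$ be the number of external edges, and let $W(U):=\sum_{v\in U}w_v^2$.

\begin{lemma}\label{lm:red}
For any $G$ there is a weighted planar graph $H$ with $V(G)\subseteq V(H)$, $W(V(H))=O(Q)$, and weights $O(\Delta+1)$, in which the edges of $G$ are represented by edge-disjoint paths.
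\end{lemma}
\begin{proof}
Take a drawing with $\crs(G)$ crossings, put a node on each crossing, and subdivide every resulting edge. Replace each original node $v$ of degree $d\ge2$ by a plane balanced binary tree rooted at $v$, whose $d$ leaves take over its edges in cyclic order. A tree node with $j$ leaves in its subtree has weight $j$ and, unless it is the root, is joined to its parent by $j$ edges. All other nodes have weight $1$. The squared weights in the tree sum to $O(d^2)$.
\end{proof}

Two absolute constants $\delta,\eta\in(0,1]$ will be fixed in Lemma~\ref{lm:step}. Multiplying all weights by a constant, we assume that $w_v\ge20/\eta$.

By Koebe's theorem \cite{Ko36}, there are disks $D_v$ of radii $r_v$ with disjoint interiors such that adjacent nodes have tangent disks. We identify a node with the center of its disk, and an edge $f=uv$ with the segment between the centers, of length $|f|=r_u+r_v$. For a node set $X$, let $R(X)$ be the smallest radius of a disk containing all $D_v$, $v\in X$. Define
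\[
\nu(X):=\sum_{v\in X}w_vr_v,\qquad t(X):=\frac{\nu(X)}{R(X)},\qquad
\tau(U):=\max\Big(\sum_jt(X_j)^4\Big)^{1/4},
\]
where the maximum is over partitions $\{X_j\}$ of $U$, and $t(\emptyset)=\tau(\emptyset)=0$. Rescaling the packing changes neither $t$ nor $\tau$. The \emph{thickness} of $U$ is
\[
T(U):=\tau(U)+\delta e(U).
\]

\begin{lemma}\label{lm:tau}
\begin{enumerate}
\item[(a)] $\tau$ is monotone, $t(U)\le\tau(U)\le\sqrt{W(U)}$, and $\tau(\{v\})=w_v$.
\item[(b)] For disjoint $U,U'$, we have $\tau(U)^4+\tau(U')^4\le\tau(U\cup U')^4$ and $\tau(U\cup U')\le\tau(U)+\tau(U')$.
\item[(c)] If $|X|\ge2$ and $X$ lies in a disk of radius $r$, then $r_v\le2r$ for $v\in X$, and $\nu(X)\le3r\tau(X)$.
\item[(d)] The sum of $\min\{|f|,r\}$ over the internal edges $f$ of $U$ with an end in $B(x,r)$ is at most $Cr\tau(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\sum_{v\in X}r_v^2\le R(X)^2$, the Cauchy--Schwarz inequality gives $t(X)^2\le W(X)$. This and the definition imply (a) and the first part of (b). The second part follows from $t(X)\le t(X\cap U)+t(X\cap U')$ for $X\subseteq U\cup U'$ and Minkowski's inequality. Part (c) holds because no disk $D_v$ contains another node.

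In (d), the ends of the edges of length at most $r$ form a set $X$ with $R(X)\le3r$. These edges have total length at most $4\nu(X)\le12r\tau(U)$. A longer edge has an end $v$ such that $r_v>r/2$ and $D_v$ meets $B(x,2r)$. There are $O(1)$ such nodes, each with at most $4\tau(U)$ edges.
\end{proof}

A \emph{wire} is a closed connected semialgebraic subset of the plane. Any two points of a wire are joined within it by a semialgebraic path. A family of wires has \emph{load} $k$ if every disk of radius $1$ meets at most $k$ of them.

Let $U_1,\dots,U_q$ partition $U$. A \emph{plan} for this partition, of \emph{length} $\lambda$ and \emph{thickness} $T$, consists of the following:
\begin{itemize}
\item a segment $I$ of length $\lambda$, which may be a point;
\item \emph{holes} $B(x_i,T_i)$ such that the disks $B(x_i,(1+\eta)T_i)$ are disjoint and contained in $I^T$;
\item for each edge between distinct parts $U_i,U_j$, a wire in $I^T$ meeting holes $i$ and $j$;
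\item for each external edge of $U$ with an end in $U_i$, an unbounded wire meeting hole $i$.
\end{itemize}
Wires may cross each other and may pass through other holes.

\section{Decomposition Trees with Small Total Thickness}\label{sc:dec}
For a partition $U_1,\dots,U_q$, we write $\Sigma:=\sum_i\tau(U_i)^2$ and let $F$ be the union of the one-node parts. The first lemma draws the sparse part of a set and leaves holes for its dense parts. In it, the constants $C$ and $C_1$ do not depend on $\delta$ or $\eta$.

\begin{lemma}\label{lm:local}
Suppose that $|U|\ge2$ and $U$ lies in an axis-parallel square $S$ of side $\sigma\ge T(U)$. Then $U$ has a partition $U_1,\dots,U_q$ such that:
\begin{enumerate}
\item[(i)] it has a plan of length $0$, thickness $C_1\sigma$, and load $O(1/\delta)$, with $T_i\ge T(U_i)$;
\item[(ii)] the numbers $n_i$ of edges between $U_i$ and $U\setminus U_i$ satisfy $\sum_in_i^2\le C\sigma^2$;
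\item[(iii)] $\nu(U)\le2\nu(F)+C\Sigma+2\sigma\delta e(U)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Local scale.} Draw each internal edge as its segment, with mass $1$. Draw each external edge as the rightward ray from its end in $U$, with mass $\delta$. Let $\mu$ be length measure on this drawing, weighted by mass. A disk $B$ of radius $r$ satisfies
\begin{equation}\label{eq:mu}
\mu(B)\le4\nu(U)+2r\delta e(U)\le12\sigma^2+2r\sigma .
\end{equation}
Call $B=B(x_B,r_B)$ \emph{heavy} if $\tau(U\cap B)\ge r_B$ or $\mu(B)\ge r_B^2$. By (\ref{eq:mu}), heavy disks have radius at most $5\sigma$. Define
\[
s(x):=\max\Big\{1,\ \sup_{B\text{ heavy}}\big(r_B-|x-x_B|/100\big)\Big\}.
\]
This function is $(1/100)$-Lipschitz, $s\le5\sigma$, and $B(x,2s(x))$ is never heavy. Moreover $s(v)\ge w_v$ for $v\in U$, since $B(v,w_v)$ is heavy.

Choose a maximal set of points $x_i\in S$ for which the disks $B(x_i,s_i/3)$ are disjoint, where $s_i:=s(x_i)$. Then $\sum s_i^2\le C\sigma^2$. By maximality and the Lipschitz property, the disks $B(x_i,s_i)$ cover $S$. The Lipschitz property and an area count also give the following.
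\begin{quote}
$(*)$ For any $x$, only $O(1)$ disks $B(x_i,20s_i)$ meet $B(x,20s(x))$, and they have $2/3\le s_i/s(x)\le3/2$.
\end{quote}

\emph{Partition.} An edge \emph{crosses} a disk if it meets both the disk and its complement. Averaged over $\rho\in[s_i,2s_i]$, the mass of the edges crossing $B(x_i,\rho)$ is at most $\mu(B(x_i,2s_i))/s_i\le4s_i$. Fix a disk $B_i:=B(x_i,\rho_i)$, $\rho_i\in[s_i,2s_i]$, meeting this bound. Put each node in the part $U_i$ of the first $B_i$ containing it. Empty parts are ignored.

An edge \emph{visits} $i$ if it meets $B_i\cap S$ and is not internal to a part. Such an edge crosses some $B_j$ that meets $B_i$, possibly $B_i$ itself. Otherwise it would lie in $B_i$, and its two ends would lie in exactly the same disks. By $(*)$, the edges visiting $i$ have mass at most $Cs_i$. Hence $n_i\le Cs_i$, which proves (ii). Since $\tau(U_i)\le2s_i$, we also have $T(U_i)\le C_0s_i$ for an absolute $C_0\ge1$.

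\emph{Plan.} Give the edges visiting $i$ evenly spaced points on a diameter of slope $1$ of $B(x_i,s_i/6)$. At each point draw an axis-parallel cross with arms of length $10s_i$. The wire of an edge is the union of its crosses. It is connected, because the disks $B_i$ cover $S$ and crosses belonging to intersecting disks intersect. For an external edge, choose a disk $B_i$ containing the point where its ray leaves $S$, and extend the right arm of that cross to infinity.

Parallel arms belonging to the same $i$ are spaced $\Omega(\delta)$ apart, so $(*)$ gives load $O(1/\delta)$. For the extended arms, apply $(*)$ on the line containing the right side of $S$. Now enlarge the picture by the factor $6C_0$, and take the images of the disks $B(x_i,s_i/6)$ as holes. The doubled holes are disjoint, $T_i=C_0s_i$, and everything except the extended arms lies in a disk of radius $C_1\sigma$. This proves (i).

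\emph{Inequality.} We return to the original scale. If $U_i\neq\emptyset$, then $s_i>1$, so some heavy disk $B$ has $r_B-|x_i-x_B|/100\ge s_i/2$. It follows that
\[
B(x_i,s_i/3)\subseteq B(x_B,101r_B),\qquad r_B\le s(x_B)\le3r_B .
\]
Apply the Vitali covering lemma to the disks $B(x_B,101r_B)$. We obtain a disjoint subfamily $\mathcal B$ of these heavy disks with
\[
\sum_{U_i\ne\emptyset}s_i^2\le C\sum_{B\in\mathcal B}r_B^2 .
\]
All members of $\mathcal B$ lie within distance $C\sigma$ of $S$. By (\ref{eq:mu}), those with $\mu(B)\ge r_B^2$ contribute at most $4\nu(U)+C\sigma\delta e(U)$ to the last sum.

Every other member satisfies $r_B\le\tau(U\cap B)\le\sum_j\tau(U_j)$, summed over the disks $B_j$ meeting $B$. By $(*)$, there are $O(1)$ such disks, each of size comparable to $B$. Thus each $B_j$ meets $O(1)$ members of $\mathcal B$, and these members contribute at most $C\Sigma$.

A part with at least two nodes has $\nu(U_i)\le6s_i\tau(U_i)$ by Lemma~\ref{lm:tau}(c). Therefore
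\[
\nu(U)-\nu(F)\le C\sqrt\Sigma\,\sqrt{\Sigma+\nu(U)+\sigma\delta e(U)}
\le C\Sigma+\tfrac12\nu(U)+\sigma\delta e(U),
\]
which is (iii).
\end{proof}

We next describe one step of the decomposition. Its progress is measured by the potential
\[
\Phi(U):=\tau(U)^2-\delta^{3/2}e(U)^2 .
\]
\begin{lemma}\label{lm:step}
There are absolute constants $\delta,\eta\in(0,1]$ and $c_0,C_2>0$ with the following property. Every $U$ with $|U|\ge2$ can be partitioned into $O(1)$ \emph{groups}, and the groups into \emph{children} $U_1,\dots,U_q$, so that:
\begin{enumerate}
\item[(i)] the groups have $O(T(U))$ external edges in total;
\item[(ii)] each group $Y$ is either a child with $|Y|=1$ or $T(Y)\le T(U)/(1+\eta)$, or its partition into children has a plan of length $0$, thickness $T(U)/2$, and load $O(1)$, with $T_i\ge T(U_i)$;
\item[(iii)] $\sum_i\Phi(U_i)+C_2W(F)\ge\Phi(U)+c_0T(U)^2$.
\end{enumerate}
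\end{lemma}
\begin{proof}
Write $\tau,e,T$ for $\tau(U),e(U),T(U)$. We choose, in this order, a small constant $\gamma<1/32$, a large constant $m$, and small constants $\delta$ and $\eta$. The constants $C$ below do not depend on these choices.

The first two cases use a common cut. Let $g$ be a monotone subadditive function on the subsets of $U$, with $g(\{v\})<g(U)/32$ for all $v$. Take a smallest disk $B(x,r)$ with $g(U\cap B(x,r))\ge g(U)/32$. Then $r>0$. As $B(x,2r)$ is covered by $16$ disks of radius less than $r$, we have $g(U\cap B(x,2r))\le g(U)/2$. For $\rho$ uniform in $[r,2r]$, put
\[
U_1:=U\cap B(x,\rho),\qquad U_2:=U\setminus U_1 .
\]
Both sets have $g$-value at least $g(U)/32$. By Lemma~\ref{lm:tau}(d), the expected number of edges between them is at most $C\tau$. In Cases 1 and 2, these two sets are both the groups and the children.

\emph{Case 1: $\delta e>\tau$.} Let $g(X)$ count the external edges of $U$ with an end in $X$. Then $g(\{v\})\le4\tau<4\delta e<e/32$. Choose $\rho$ cutting at most $C\tau\le C\delta e$ edges. We get $e(U_i)\le(31/32+C\delta)e$ and $e(U_1)+e(U_2)\le(1+2C\delta)e$. For small $\delta$, these imply
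\[
T(U_i)\le T-\frac{\delta e}{64}\le\frac{127}{128}T,\qquad e(U_1)^2+e(U_2)^2\le\frac{63}{64}e^2 .
\]
Consequently $\Phi(U_1)+\Phi(U_2)-\Phi(U)\ge\delta^{3/2}e^2/64-\delta^2e^2\ge T^2/4$ for small $\delta$. This proves the lemma in Case 1.

\emph{Case 2: $\delta e\le\tau$, and $t(X)<\gamma\tau$ for all $X\subseteq U$.} Use $g=\tau(\cdot)$. Lemma~\ref{lm:tau}(b) gives $\tau(U_i)^4\le(1-32^{-4})\tau^4$. Let $\{X_j\}$ attain the maximum defining $\tau$. We bound the loss in $\sum_jt(X_j)^4$ caused by splitting each $X_j$ between $U_1$ and $U_2$.

If $R(X_j)\le r$, then $X_j$ is split with probability at most $2R(X_j)/r$, and only if its disks lie in $B(x,4r)$. Its expected loss is at most $2t(X_j)^3\nu(X_j)/r$. The sets that can be split have total $\nu$-value at most $4r\tau$, so these bounds sum to at most $8\gamma^3\tau^4$.

If $R(X_j)>r$, then $t(X_j\cap U_2)\ge t(X_j)-\nu(X_j\cap U_1)/r$. Its loss is therefore at most $4t(X_j)^3\nu(X_j\cap U_1)/r$. Since $|U_1|\ge2$, we have $\nu(U_1)\le6r\tau$, and these bounds sum to at most $24\gamma^3\tau^4$.

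By Markov's inequality, some $\rho$ cuts at most $C\tau$ edges and satisfies $\tau(U_1)^4+\tau(U_2)^4\ge(1-48\gamma^3)\tau^4$. For small $\gamma$, there is thus a constant $c_1\in(0,1]$ with
\begin{equation}\label{eq:grow}
\Sigma\ge\frac{(1-48\gamma^3)\tau^4}{\max_i\tau(U_i)^2}\ge\frac{1-48\gamma^3}{\sqrt{1-32^{-4}}}\,\tau^2\ge(1+c_1)\tau^2 .
\end{equation}

\emph{Case 3: $\delta e\le\tau$, and $t(X)\ge\gamma\tau$ for some $X\subseteq U$.} Put $\sigma:=T/(2C_1)$, and rescale the packing so that $R(X)=m\sigma$. Lay down a randomly translated grid of half-open squares of side $\sigma$. For each square containing a node of $X$, the nodes of $U$ in that square form a group. Call these groups $Y_1,\dots,Y_p$, so that $p\le Cm^2$. The remaining nodes, if any, form a group $Y_0$.

The groups $Y_1,\dots,Y_p$ lie in a fixed disk of radius $2m\sigma$, and the grid cuts an edge $f$ with probability at most $\min\{1,2|f|/\sigma\}$. By Lemma~\ref{lm:tau}(d), we can fix a translation for which at most $Cm\tau$ edges join different groups.

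Partition by Lemma~\ref{lm:local} each $Y_j$ with $j\ge1$, $|Y_j|\ge2$, and $T(Y_j)\le\sigma$. Its plan has thickness $C_1\sigma=T/2$. Every other group is itself a child. We claim that, for all $j\ge1$,
\begin{equation}\label{eq:group}
\nu(Y_j)\le2\nu(F\cap Y_j)+C\sum_{U_i\subseteq Y_j}\tau(U_i)^2+3\sigma\delta e(Y_j).
\end{equation}
This is clear for one-node groups and for groups partitioned by Lemma~\ref{lm:local}. Any other group has $\nu(Y_j)\le3\sigma\tau(Y_j)$ and $T(Y_j)>\sigma$. If $\tau(Y_j)\ge\sigma/2$, then $\nu(Y_j)\le6\tau(Y_j)^2$. Otherwise $\delta e(Y_j)>\tau(Y_j)$, and $\nu(Y_j)\le3\sigma\delta e(Y_j)$. The claim follows.

A one-node group $Y_j$, $j\ge1$, is contained in $X$, and the nodes of the larger groups have radii at most $2\sigma$. Thus all disks of $Y_1\cup\dots\cup Y_p$ lie in a disk of radius $Cm\sigma$, so $\nu(F\setminus Y_0)\le Cm\sigma\sqrt{W(F)}$. Also $\delta\sum_je(Y_j)\le\delta e+C\delta m\tau\le2\tau$. Summing (\ref{eq:group}) gives
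\[
\gamma m\sigma\tau\le\nu(X)\le Cm\sigma\sqrt{W(F)}+C\Sigma+6\sigma\tau .
\]
Recall that $\sigma\ge\tau/(2C_1)$. For large $m$, either $W(F)\ge\gamma^2\tau^2/C$ or $\Sigma\ge2\tau^2$. With a suitable $C_2$, we obtain
\begin{equation}\label{eq:gain}
\Sigma+C_2W(F)\ge2\tau^2 .
\end{equation}

Finally, if $j\ge1$ and $|Y_j|\ge2$, then $\nu(Y_j)\le3\sigma\tau\le\nu(X)/2$, and hence $t(X\setminus Y_j)\ge\gamma\tau/2$. The same bound holds for $j=0$, since $Y_0$ misses $X$. By Lemma~\ref{lm:tau}(b), all these groups have $\tau(Y_j)^4\le(1-\gamma^4/16)\tau^4$.

\emph{Completion of Cases 2 and 3.} Here $\tau\le T\le2\tau$, and (i) holds. Every group $Y$ with at least two nodes has $e(Y)\le e+Cm\tau$ and $\tau(Y)\le(1-c_2)\tau$, where $c_2>0$ depends only on $\gamma$. Thus $T(Y)\le(1-c_2/4)T$ for small $\delta$, and (ii) holds for small $\eta$.

An external edge of a child leaves $U$, joins two groups, or joins two children of one group. The triangle inequality and Lemma~\ref{lm:local}(ii) give $(\sum_ie(U_i)^2)^{1/2}\le e+Cm\tau$. Since $e\le\tau/\delta$,
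\[
\delta^{3/2}\Big(\sum_ie(U_i)^2-e^2\Big)\le Cm^2\delta^{1/2}\tau^2\le\frac{c_1}2\tau^2
\]
for small $\delta$. Together with (\ref{eq:grow}) or (\ref{eq:gain}), this proves (iii) with $c_0=c_1/8$.
\end{proof}

From now on, all these constants are fixed. Starting from $V(H)$, apply Lemma~\ref{lm:step} recursively to the children until only single nodes remain. Let $\mathcal T$ be the resulting tree, and write $W:=W(V(H))$.

\begin{lemma}\label{lm:tree}
The tree $\mathcal T$ has depth $O(\log W)$, and the sum of $T(U)^2$ over its non-leaves is $O(W)$.
\end{lemma}
\begin{proof}
The root has thickness $\tau(V(H))\le\sqrt W$, and every thickness is at least $1$. By (ii), thickness decreases by a factor of at least $1+\eta$ from a set to each non-leaf child. This bounds the depth. Summing (iii) over the tree, the potentials telescope and each node of $H$ occurs in one set $F$. Hence
\[
c_0\sum_UT(U)^2\le\sum_v\Phi(\{v\})-\Phi(V(H))+C_2W\le(1+C_2)W,
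\]
where we used $e(V(H))=0$.
\end{proof}

\section{Embedding Algorithm}\label{sc:emb}
\subsection{Enlarging the Holes of a Plan}
Fix a desired area $a_v>0$ for each node of $H$, and a large absolute constant $k$. We call $U$ \emph{$(A,T)$-flexible} if, for every convex polygon $K$ with $|K|\ge A$, there are:
\begin{enumerate}
\item[(F1)] convex polygons $K_v$, $v\in U$, with $|K_v|\ge a_v$, whose neighborhoods $K_v^{w_v/2}$ are disjoint and contained in $K^T$;
\item[(F2)] a wire for each edge with an end in $U$, which meets $K_v^{w_v/4}$ for each such end $v$, lies in $K^T$ if the edge is internal, and is unbounded if it is external;
\end{enumerate}
such that
\begin{enumerate}
\item[(F3)] every unit disk meets at most $2k$ wires, and at most $k$ if it is disjoint from $K^T$.
\end{enumerate}
Flexibility is preserved when $A$ or $T$ increases. A single node is $(a_v,w_v/2)$-flexible: take $K_v=K$, and use evenly spaced vertical rays starting on a horizontal segment of length $w_v/4$ with one end in $K$. We require the property for all convex polygons because the next construction may produce very thin ones.

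\begin{lemma}\label{lm:inflate}
Suppose that the partition $U_1,\dots,U_q$ of $U$ has a plan of length $\lambda$, thickness $T$, and load $k'$, with hole radii $T_i\ge10/\eta$. Suppose that each $U_i$ is $(A_i,T_i)$-flexible and that $k\ge Ck'/\eta$. Then $U$ is $(A,T)$-flexible, where
\[
\sqrt A=\Big(\sum_iA_i\Big)^{1/2}+2\lambda .
\]
\end{lemma}
\begin{proof}
\emph{Clearing the holes.} A wire meeting $B(x_i,(1+\eta/2)T_i)$ must meet its boundary, so there are at most $Ck'T_i$ such wires. Give them distinct circles centered at $x_i$, with radii evenly spaced in $[(1+\eta/4)T_i,(1+\eta/2)T_i]$. Whenever a wire meets its own circle, delete its part inside the circle and add the circle.

The wires remain connected, and now avoid the open disks of radii $(1+\eta/4)T_i$. A wire for an edge with an end in $U_i$ contains its circle around $x_i$. The disks $B(x_i,(1+\eta/2)T_i)$ are more than $2$ apart, so the new load is at most $Ck'/\eta\le k$.

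\emph{Allocating area.} Let $|K|\ge A$. Rotate the plan so that $I$ is parallel to a diameter of $K$, and let $h$ be the extent of $K$ in the perpendicular direction. Then $|K|\ge h^2/2$. The convex polygon $\{y: y+I\subseteq K\}$ has area at least
\[
|K|-\lambda h\ge\sqrt{|K|}\,\big(\sqrt{|K|}-\sqrt2\lambda\big)\ge\sum_iA_i .
\]
Choose a convex polygon $K'$ inside it with area exactly $\sum_iA_i$.

We use the existence theorem for power diagrams \cite{AHA,GLSY}: for distinct points $x_i$ and positive numbers $A_i$ summing to $|K'|$, there are reals $b_i$ such that, with $u(y):=\max_j(\langle x_j,y\rangle-b_j)$, each convex polygon
\[
P_i:=\{y\in K':\langle x_i,y\rangle-b_i=u(y)\}
\]
has area $A_i$.

For $z\in\mathbb R^2$, let $y$ minimize $u(y)+|z-y|^2/2$ over $K'$, and put $\Psi(z):=z-y$. By the optimality condition for convex functions,
\[
\Psi^{-1}(x)=x+\operatorname*{argmax}_{y\in K'}\big(\langle x,y\rangle-u(y)\big).
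\]
In particular, $\Psi^{-1}(x_i)=x_i+P_i$. If $y$ and $y'$ are maximizers for $x$ and $x'$, then $\langle x-x',y-y'\rangle\ge0$. Hence $|x-x'|\le|(x+y)-(x'+y')|$, and $\Psi$ is $1$-Lipschitz.

The map $\Psi$ is semialgebraic, and its fibers are nonempty and convex. It is a closed map because $z-\Psi(z)$ is bounded. It follows that the preimage of a wire is a wire: a splitting of the preimage into two disjoint closed sets would respect the fibers, and would therefore split the wire. Moreover,
\begin{equation}\label{eq:incl}
\Psi^{-1}(I^T)\subseteq K'+I^T\subseteq K^T,\qquad
Z_i:=(x_i+P_i)^{T_i}\subseteq\Psi^{-1}(B(x_i,T_i)).
\end{equation}

\emph{Assembling.} Apply the flexibility of $U_i$ to the polygon $x_i+P_i$. Property (F1) follows from (\ref{eq:incl}). Keep the wires of the internal edges of $U_i$. For an external edge of $U_i$ with end $v\in U_i$, follow a path in its unbounded wire, starting in $K_v^{w_v/4}$. Stop when its $\Psi$-image first reaches the circle assigned to this edge around $x_i$. Join this path to the preimage of the edge's cleared plan wire. Doing this at each end in $U$ gives (F2).

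For (F3), let $D$ be a unit disk. Its image lies in a unit disk, so $D$ meets at most $k$ preimages of plan wires. Everything retained from $U_i$ is mapped into $B(x_i,(1+\eta/2)T_i)$, so $D$ meets such material for at most one $i$.

If $D$ meets $Z_i$, then $\Psi(D)\subseteq B(x_i,T_i+2)$. As $\eta T_i/4>2$, the disk $D$ meets no preimage of a plan wire, and so meets at most $2k$ wires. If $D$ meets no $Z_i$, it meets at most $k$ retained paths, and again at most $2k$ wires. If $D$ is disjoint from $K^T$, it meets only preimages of plan wires.
\end{proof}

\subsection{Plan-Based Embedding}
Theorem~\ref{th:main} is a consequence of the following geometric statement.
\begin{theorem}\label{th:core}
For a sufficiently large absolute constant $k$ and any areas $a_v>0$, the set $V(H)$ is $(A,\sqrt W)$-flexible with
\[
\sqrt A=\Big(\sum_va_v\Big)^{1/2}+O\big(\sqrt{W\log W}\big).
\]
\end{theorem}
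\begin{proof}
For a large constant $C_3$, define areas on $\mathcal T$ by
\[
A(\{v\}):=a_v,\qquad \sqrt{A(U)}:=\Big(\sum_iA(U_i)\Big)^{1/2}+C_3T(U),
\]
where the $U_i$ are the children of $U$. We show from the leaves upward that $U$ is $(A(U),T(U))$-flexible. All plans used will have load $O(1)$, so a single $k$ suffices. All hole radii will be at least $\min_vw_v/2\ge10/\eta$.

Let $U$ be a non-leaf and $T:=T(U)$. Each group $Y$ of $U$ is flexible with area $\sum_{U_i\subseteq Y}A(U_i)$ and thickness $T/(1+\eta)$. For a one-node group, this holds because $w_v/2\le T/2$. For the others, it follows from Lemma~\ref{lm:step}(ii) and induction, using Lemma~\ref{lm:inflate} with $\lambda=0$ when the group has a plan.

Now give each group a hole of radius $T/(1+\eta)$. Place the centers $3T$ apart on a horizontal segment $I$ of length $O(T)$. Give the $O(T)$ edges of Lemma~\ref{lm:step}(i) evenly spaced heights in $[0,T/4]$. The wire of an edge is the translate of $I$ at its height, extended to a line if the edge leaves $U$. This is a plan of thickness $T$ and load $O(1)$ for the partition into groups. Lemma~\ref{lm:inflate} completes the induction.

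Let $S_j$ be the total area of the sets at depth $j$ and the leaves at smaller depths. Minkowski's inequality gives
\[
\sqrt{S_j}\le\sqrt{S_{j+1}}+C_3\Big(\sum_{U\text{ non-leaf at depth }j}T(U)^2\Big)^{1/2}.
\]
Sum over $j$, and apply the Cauchy--Schwarz inequality and Lemma~\ref{lm:tree}.
\end{proof}

\subsection*{Edge-Congestion}
We now prove Theorem~\ref{th:main}. Take $H$ from Lemma~\ref{lm:red}, so that $W=O(Q)$ and $\log W=O(\log N)$. For a large constant $C_4$, put
\[
L:=\frac{C_4\sqrt Q}{\epsilon}\left(\sqrt{\frac{\log N}N}+\frac1{\ell_1}\right)\ge1 .
\]
Set $a_v:=L^2$ for $v\in V(G)$ and $a_v:=1$ otherwise. Theorem~\ref{th:core} then gives $\sqrt A\le(1+\epsilon/4)L\sqrt N$.

Tile an $L\ell_1\times L\ell_2$ rectangle by squares of side $L$. The squares represent host nodes, and their common sides represent host edges. Let $K$ be the rectangle obtained by removing a margin of width $\sqrt W\le\epsilon L\ell_1/40$. Then
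\[
\sqrt{|K|}\ge(1-\epsilon/20)L\sqrt{(1+\epsilon)N}\ge(1+\epsilon/4)L\sqrt N .
\]
We therefore obtain polygons $K_v$ and wires inside the tiled rectangle.

Any $j$ of the polygons $K_v$, $v\in V(G)$, have total area at least $jL^2$, so they meet at least $j$ squares. By Hall's theorem, we can assign to each $v\in V(G)$ a distinct square $\phi(v)$ containing a point $p_v\in K_v$.

For an edge $uv$ of $G$, take the wires of its path in $H$. Join consecutive wires by segments inside the convex sets $K_x^{w_x/4}$ of the intermediate nodes $x$, and attach $p_u$ and $p_v$ in the same way. This gives a connected set. The host edges whose closed sides meet this set contain a path from $\phi(u)$ to $\phi(v)$, on which we route $uv$.

Fix one side. It is covered by $O(L)$ unit disks, so it meets $O(L)$ wires. Each node $x$ of $H$ accounts for at most $4w_x$ joining segments. If $K_x^{w_x/4}$ meets the side, then $K_x^{w_x/2}$ contains an interval of length $w_x/2$ on the line through the side, centered on the side. These intervals are disjoint and have length $O(\Delta+1)$. Hence the weights of such nodes sum to $O(L+\Delta)$. The edge-congestion is $O(L+\Delta)$, as required.\eop

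\section{Lower Bound on Edge-Congestion}\label{sc:low}
We prove Theorem~\ref{th:lower} with a thickened version of Leighton's tree of meshes \cite{Le84}. We may assume that $N$ is large. If $\Delta\ge\log_2N$, a star with $\Delta$ edges, padded with isolated nodes, requires edge-congestion $\Delta/4$ and suffices. Otherwise let $q:=\lfloor\Delta/5\rfloor$.

Take a complete $4$-ary tree of depth $h$. Replace each tree node at depth $j$ by an $m_j\times m_j$ mesh, where $m_j:=2^{h-j}$. Join the top rows of its four children by planar matchings to the four halves of its leftmost and rightmost columns. The resulting graph is planar, has maximum degree at most $4$, and has $4^h$ nodes at each depth.

Replace every edge by $q$ paths of length two, and attach $q$ pendant nodes to every mesh node. Choose the largest $h$ for which there are at most $N$ nodes, and pad with isolated nodes. Then $h=\Theta(\log N)$ and $N=\Theta(qh4^h)$.

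Fix an embedding, and measure distances between guest nodes in the host. For a mesh $P$, let $q\Lambda(P)$ be the total length of the routes arising from its mesh edges, its pendant edges, and its matching to its parent. Let $\Lambda_j$ be the sum of $\Lambda(P)$ over the meshes at depth $j$.

Suppose that $P$ has depth $j$ and parent $P'$, and choose uniform nodes $a\in P$ and $a'\in P'$. Travel from $a$ along its row to a random column, up that column, across the matching, and then along a row and a column of $P'$ to $a'$. Each edge is used with probability $O(1/m_j)$. The expected distance from $a$ to $a'$ is therefore $O((\Lambda(P)+\Lambda(P'))/m_j)$. The expected distance from $a$ to a random pendant neighbor is at most $\Lambda(P)/m_j^2$.

Choose a random root-to-leaf sequence of meshes $P_0,\dots,P_h$, and independent uniform nodes $a_j\in P_j$. For $i\le h/2$, let $b$ be a random pendant neighbor of $a_J$, where $J$ is uniform in $\{i+1,\dots,h\}$. Given $P_i$ and $a_i$, the node $b$ is uniform among $q(h-i)m_i^2$ nodes with distinct images. Its expected distance from $a_i$ is thus $\Omega(m_i\sqrt{qh})$. By the preceding paragraph, this distance is also $O(\sum_{j\ge i}\Lambda_j/(4^jm_j))$. Hence
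\[
\sum_{j\ge i}2^{i-j}\Lambda_j=\Omega\big(4^h\sqrt{qh}\big).
\]
Summing over $i\le h/2$ shows that the total route length $q\sum_j\Lambda_j$ is $\Omega(N\sqrt{qh})$. The host has $O(N)$ edges, so some edge has congestion $\Omega(\sqrt{qh})=\Omega(\sqrt{\Delta\log N})$. This dominates $\Delta$ in the present case.\eop

\section{Concluding Remarks}
The main remaining question is whether Corollary~\ref{cr:minor} holds for a host with exactly $N$ nodes. We have not proved this. Our spare nodes come from the space between the polygons in Lemma~\ref{lm:inflate}, which carries wires and no guest nodes. Theorem~\ref{th:main} does give bounded-degree planar graphs an edge-congestion of $o(\log N)$ on suitable grids with $N+o(N)$ nodes, for example by taking $\epsilon=(\log N)^{-1/4}$.

It would also be interesting to attain the optimal edge-congestion together with a dilation of $O(\sqrt N)$, and to carry out the construction in polynomial time from a given drawing.

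\end{document}
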